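\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\alph*)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\stopmark}{\hfill\ensuremath{\Diamond}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zl}{\mathbb{Z}_{(p)}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\inc}{\operatorname{in}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Krull--Remak--Schmidt Theorems]{Krull--Remak--Schmidt Theorems\\ for Homotopy Types}
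\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every nilpotent rational space of finite type is a product of
indecomposable spaces in an essentially unique way, and that simply connected
rational spaces of finite type decompose uniquely as wedges. Both statements
also hold for the localization at a prime of any simply connected finite
complex. No positive weights and no (co)multiplication are assumed. Over the
integers we obtain uniqueness and cancellation when the rationalization has no
Eilenberg--MacLane factor, or no spherical wedge summand, respectively. For
example, a simply connected finite complex with non-zero Euler characteristic
can be cancelled from any product.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a pointed connected CW complex and $p$ a prime. Call $X$
\emph{product indecomposable} if it is not contractible and is not homotopy
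equivalent to a product of two non-contractible spaces. Define \emph{wedge
indecomposable} in the same way. We ask whether the indecomposable pieces of
$X$ are determined by $X$.

For products we answer this question under any one of the following conditions:
\begin{enumerate}[label={(P\arabic*)}]
\item\label{P1} $X$ is a nilpotent rational space of finite type;
\item\label{P2} every homotopy group of $X$ is finite;
\item\label{P3} $X$ is simply connected and every $\pi_n(X)$ is a finitely
  generated module over the ring $\Z_p$ of $p$-adic integers;
\item\label{P4} $X$ is simply connected, of finite type over $\Zl$, and its
  homotopy groups or its homology groups vanish in large degrees;
\item\label{P5} $X$ is simply connected, of finite type over $\Z$, and its
  rationalization $X_\Q$ has no factor $K(\Q,n)$.
\end{enumerate}
For wedges the conditions are:
\begin{enumerate}[label={(W\arabic*)}]
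\item\label{W1} $X$ is a simply connected rational space of finite type;
\item\label{W2} $X$ is the $p$-localization of a simply connected finite complex;
\item\label{W3} $X$ is a simply connected finite complex and $X_\Q$ has no
  wedge summand $S^n_\Q$.
\end{enumerate}

Some condition is needed. Hilton and Roitberg \cite{HR} found a manifold
$E\not\simeq Sp(2)$ with $E\times S^3\simeq Sp(2)\times S^3$, and Hilton
\cite{Hil} gave similar examples for wedges. Wilkerson \cite{Wil} proved that
uniqueness is restored by localizing at a prime for finite H-spaces and
co-H-spaces. Gray \cite{Gra} treated $p$-complete H-spaces and co-H-spaces of
finite type. For rational spaces, Body and Douglas \cite{BD78,BD80} and Douglas
and Renner \cite{DR} proved uniqueness when the minimal model has positive
weights. This covers formal spaces, but there are finite complexes without
positive weights (cf.\ \cite{MT}). As far as we know, the problem has remained
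open for general rational and $p$-local spaces. Our results settle it under
the finiteness conditions above.

\subsection*{Unique decomposition}

We allow infinite products and wedges, provided that for each $n$ all but
finitely many of the pieces are $n$-connected.

\begin{theorem}[{cf.\ Theorem \ref{t:krs}}]\label{t:intro-krs}
\rule{0mm}{1mm}
\begin{enumerate}[label={(\arabic*)}]
\item A space satisfying one of \ref{P1}--\ref{P5} is a product of product
  indecomposable spaces.
\item A space satisfying one of \ref{W1}--\ref{W3} is a wedge of wedge
  indecomposable spaces.
\end{enumerate}
In both cases the pieces are unique up to order and homotopy equivalence.
\end{theorem}

\subsection*{Cancellation}

The next theorem concerns spaces that are not localized. It shows that the
presence of odd spheres in the example of Hilton and Roitberg is unavoidable.

\begin{theorem}[{cf.\ Corollaries \ref{c:integral} and \ref{c:genus}}]
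Let $Z$ be a simply connected finite complex.
\begin{enumerate}[label={(\arabic*)}]
\item If $Z_\Q$ has no odd-dimensional rational sphere as a factor, for
  example if $\chi(Z)\neq0$, then $X\times Z\simeq Y\times Z$ implies
  $X\simeq Y$ for all connected spaces $X$, $Y$.
\item If $Z_\Q$ has no rational sphere as a wedge summand, then
  $X\vee Z\simeq Y\vee Z$ implies $X\simeq Y$ for all simply connected spaces
  $X$, $Y$ of finite type over $\Z$.
\item For arbitrary $Z$ and simply connected finite complexes $X$, $Y$, each
  of $X\times Z\simeq Y\times Z$ and $X\vee Z\simeq Y\vee Z$ implies
  $X_{(p)}\simeq Y_{(p)}$ for all primes $p$.
\end{enumerate}
\end{theorem}

The conclusion of (3) says that $X$ and $Y$ lie in the same genus in the sense
of Mislin \cite{Mis}.

\subsection*{Motivation}

Schn\"urer \cite{Sch} proved that the perfect derived category of a positively
graded dg algebra, with a semisimple dg subalgebra in degree zero, is a
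Krull--Remak--Schmidt category. Its objects may be infinite dimensional.
However, their minimal models are filtered by layers of finite length, and
these layers detect isomorphisms. A Fitting decomposition can therefore be
found layer by layer, and it forces the endomorphism rings of indecomposables
to be local.

We follow this plan for spaces, with homotopy or homology groups as layers.
Two things are missing. Self-maps cannot be added, so there is no local ring.
Moreover, the Fitting decomposition of a self-map yields only a retract, and a
retract need not be a factor. Both difficulties are resolved by maps
$\mu\colon X\times X\to X$ that restrict to the identity on the diagonal. Such
a map replaces an equation $g+h=1$. It arises whenever two decompositions are
compared, and it turns the Fitting retract of $g$ into a factor.

These maps are modelled on the summable normal endomorphisms in the classical
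proof for groups, and our exchange argument follows that proof (cf.\
\cite{JT}). Related arguments were used for analytic germs in \cite{HM}.
Splitting off the telescope of a self-map is a standard device, see
\cite{Wil,AK}. For finite objects, cancellation alone can also be approached
by the counting method of Lov\'asz \cite{Lov}. None of the decomposition
theorems cited here is used in our proofs.

\subsection*{Overview}

Section \ref{s:prelim} sets up a framework that covers products and wedges at
once. Section \ref{s:partitions} contains the splitting lemma and the exchange
property. In Sections \ref{s:fitting} and \ref{s:idempotents} we show that
indecomposable spaces have the exchange property, first where Fitting's lemma
applies directly and then in the remaining cases. The main theorems are
deduced in Section \ref{s:indec}.

\section{Preliminaries}\label{s:prelim}

Here we fix conventions and list the standard facts that we need. Spaces are
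pointed and connected. The result of any construction is replaced by a CW
approximation, and maps are taken up to homotopy. A simply connected space is
\textbf{of finite type over} a subring $R\subset\Q$ if its homotopy groups,
equivalently its reduced homology groups, are finitely generated $R$-modules.

\begin{enumerate}[label={(F\arabic*)}]
\item\label{F1} The homotopy and homology groups of a mapping telescope are
  the colimits of those of its terms. The homotopy groups of the homotopy
  limit of a tower are the limits of those of its terms if the $\lim^1$ terms
  vanish. This holds for Mittag-Leffler towers and for towers of compact
  groups \cite[Ch.~IX]{BK}.
\item\label{F2} Let $T$ be simply connected with $\pi_n(T)=A_n\oplus B_n$,
  where $A_n$ is a finitely generated $\Z_p$-module and $B_n$ is uniquely
  $p$-divisible. Then the $p$-completion map induces the projection onto $A_n$
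  \cite[Ch.~VI]{BK}.
\item\label{F3} A simply connected rational H-space of finite type is a
  product of spaces $K(\Q,n)$. A simply connected rational co-H-space is a
  wedge of rational spheres (see \cite{FHT,Hen}).
\item\label{F4} A simply connected space $X$ of finite type over $\Zl$ is the
  $p$-localization of a CW complex with exactly $\dim H_n(X;\F_p)$ cells in
  each dimension $n$. This is the $p$-local form of \cite[Prop.~4C.1]{Hat}.
\item\label{F5} The homotopy fibre of the projection $X\vee S\to X$ is
  $(\Omega X)_+\wedge S$, naturally in $X$ and $S$.
\end{enumerate}

Let $\cK$ be a category with a zero object and finite products, and let $\pi$
be a functor from $\cK$ to graded groups. We assume:
\begin{enumerate}[label={(K\arabic*)}]
\item $\pi$ preserves finite products;
\item a morphism $f$ is an isomorphism if $\pi(f)$ is bijective;
\item\label{K3} for every split epimorphism $r\colon Y\to X$ there is a
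  morphism $\kappa\colon F\to Y$ that maps $\pi(F)$ isomorphically onto
  $\ker\pi(r)$.
\end{enumerate}
We often write $f$ for $\pi(f)$. Statements about elements of $\pi(X)$ are
meant degree by degree.

\begin{examples}\label{ex:categories}
Let $\cP$ be the homotopy category of spaces, with $\pi=\pi_*$. In \ref{K3} we
take the homotopy fibre of $r$.

For $R\subset\Q$ let $\cW_R$ be the \emph{opposite} of the homotopy category
of simply connected spaces of finite type over $R$, with
$\pi=\widetilde H^*(-;R)$. The product in $\cW_R$ is the wedge, and in
\ref{K3} we take the homotopy cofibre.

In both cases (K2) is Whitehead's theorem. Spaces satisfying
\ref{P1}--\ref{P5} are regarded as objects of $\cP$. Spaces satisfying
\ref{W1}, \ref{W2}, \ref{W3} are regarded as objects of $\cW_\Q$,
$\cW_{\Zl}$, $\cW_\Z$ respectively. Each of the eight conditions is inherited
by factors in the relevant category.\stopmark
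\end{examples}

\section{Partitions}\label{s:partitions}

In this section $(\cK,\pi)$ is any pair as above. A \textbf{partition} of an
object $X$ is a morphism $\mu\colon X\times X\to X$ with $\mu\circ\Delta=\id$,
where $\Delta$ is the diagonal. Its \textbf{axes} are the restrictions
$g,h\colon X\to X$ to the first and the second factor. On $\pi(X)$ we have
\begin{equation}\label{eq:axes}
\mu(a,b)=g(a)h(b),\qquad g(a)h(a)=a .
\end{equation}
If $\pi(X)$ is abelian, the second equation reads $g+h=1$.

\begin{lemma}\label{l:closure}
The first axes of the partitions of $X$ form a set that is closed under
composition. This set also contains all second axes.
\end{lemma}

\begin{proof}
If $\mu$, $\mu'$ are partitions with first axes $g$, $g'$, then
$(x,y)\mapsto\mu(\mu'(x,y),y)$ is a partition with first axis $gg'$.
Interchanging the two arguments of a partition interchanges its axes.
\end{proof}

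\begin{lemma}[Splitting]\label{l:splitting}
Let $\mu$ be a partition of $X$ with axes $g$, $h$. Let $\iota\colon A\to X$
and $r\colon X\to A'$ be morphisms such that $r\iota$ is an isomorphism. Put
$\pi^1=\im\pi(\iota)$ and $\pi^0=\ker\pi(r)$. Assume that $g$ restricts to an
automorphism of $\pi^1$ and that $h$ restricts to an automorphism of $\pi^0$.
Then there is an isomorphism $A\times F\to X$ that maps $\pi(A)$ onto $\pi^1$
and $\pi(F)$ onto $\pi^0$.
\end{lemma}

\begin{proof}
Choose $\kappa\colon F\to X$ for $r$ as in \ref{K3}. Every element of $\pi(X)$
is uniquely of the form $af$ with $a\in\pi^1$ and $f\in\pi^0$. By
\eqref{eq:axes} the morphism $\mu\circ(\iota\times\kappa)$ induces
$(a,f)\mapsto g(a)h(f)$ on $\pi^1\times\pi^0$, and this map is bijective.
\end{proof}

We call a non-zero object \textbf{local} if each of its partitions has an axis
that is an isomorphism. A local object is indecomposable, because $A\times B$
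has the partition $((a,b),(a',b'))\mapsto(a,b')$.

\begin{proposition}[Exchange]\label{p:exchange}
Let $X$ be local and assume $X\times X'\cong Y_1\times\dots\times Y_s$. Then
there are an index $j$ and an object $F$ such that
\[
Y_j\cong X\times F\qquad\text{and}\qquad
X'\cong F\times\prod_{k\neq j}Y_k .
\]
\end{proposition}

\begin{proof}
The case $s=1$ is trivial, and the general case follows from the case $s=2$ by
induction. So let $W=X\times X'=Y\times Z$. We write $\inc$ and $\pr$ for the
inclusions and projections of the four factors, and we regard their groups as
subgroups of $\pi(W)$. The composite
\[
X\times X\xrightarrow{\ \pr_Y\inc_X\,\times\,\pr_Z\inc_X\ }
Y\times Z=W\xrightarrow{\ \pr_X\ }X
\]
is a partition. By symmetry we may assume that its first axis is an
isomorphism. This axis is $ri$, where $i=\pr_Y\inc_X$ and $r=\pr_X\inc_Y$.
Choose $\kappa\colon F\to Y$ for $r$ as in \ref{K3}. It identifies $\pi(F)$
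with $\pi(Y)\cap\pi(X')$.

Consider
\[
X\times F\xrightarrow{\ \id\times\,\pr_{X'}\inc_Y\kappa\ }
X\times X'=W\xrightarrow{\ \pr_Y\ }Y .
\]
Since $\pi(F)$ lies in both $\pi(X')$ and $\pi(Y)$, this morphism induces
$(x,f)\mapsto i(x)f$. That map is bijective, because $ri$ is bijective and
$\pi(F)=\ker r$. Hence $Y\cong X\times F$.

The subgroup $N=\pi(F)\times\pi(Z)$ is the kernel of
$r\pr_Y\colon\pi(W)\to\pi(X)$. On $\pi(X)$ this homomorphism is the bijection
$ri$. So $N$ maps isomorphically onto $\pi(W)/\pi(X)=\pi(X')$. This means that
$\pr_{X'}\circ(\kappa\times\id)\colon F\times Z\to X'$ is an isomorphism.
\end{proof}

\begin{corollary}\label{c:cancel}
If $Z$ is a finite product of local objects, then $Z\times X\cong Z\times Y$
implies $X\cong Y$.
\end{corollary}

\begin{proof}
We may assume that $Z$ is local. Proposition \ref{p:exchange} leaves two
cases. In the first, $Z\cong Z\times F$ and $X\cong F\times Y$; then $F$ is
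zero since $Z$ is indecomposable. In the second, both $Y$ and $X$ are
isomorphic to $Z\times F$.
\end{proof}

\section{Fitting Decomposition}\label{s:fitting}

We now show that indecomposable spaces are local in the cases
\ref{P1}--\ref{P3}, \ref{P5} and \ref{W1}.

Call an endomorphism $g$ of a group \textbf{stable} if the kernels and the
images of its powers become stationary. Put $\pi^0=\ker g^N$ and
$\pi^1=\im g^N$ for $N\gg0$. By Fitting's lemma the group is the semidirect
product of $\pi^0$ and $\pi^1$, and $g$ is bijective on $\pi^1$. In the cases
\ref{P1}, \ref{P2} and \ref{W1} every endomorphism of every homotopy group is
stable. For a rational nilpotent fundamental group this is seen by passing to
its Lie algebra.

An endomorphism $g$ of a finitely generated $\Z_p$-module also gives a
decomposition $\pi^0\oplus\pi^1$. Here the powers of $g$ tend to zero on
$\pi^0$, and $g$ is bijective on $\pi^1$. The projection onto $\pi^1$ is
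$\lim_m g^{m!}$.

\begin{lemma}\label{l:retract}
Let $g\colon X\to X$ be a map. Assume that $g$ is stable on every homotopy
group, or that $X$ satisfies \ref{P3}. Then there are maps
$\iota\colon A\to X$ and $r\colon X\to A'$ such that $r\iota$ is an
equivalence, $\im\pi_*(\iota)=\pi^1$ and $\ker\pi_*(r)=\pi^0$. The map $\iota$
factors through every power of $g$. In the stable case $A'$ is the telescope
of $g$.
\end{lemma}

\begin{proof}
Let $A$ be the homotopy limit of the tower $X\xleftarrow{g}X\xleftarrow{g}\cdots$,
and let $\iota$ be the projection to the first term. By \ref{F1} it maps
$\pi_*(A)$ isomorphically onto $\pi^1$.

Let $T$ be the telescope of $g$. In the stable case $\pi_*(T)=\pi_*(X)/\pi^0$,
and we take $A'=T$. In case \ref{P3} we have
$\pi_*(T)=\pi^1\oplus\pi^0[g^{-1}]$. In each degree a power of $g$ maps
$\pi^0$ into $p\pi^0$ and kills the torsion of $\pi^0$. So $\pi^0[g^{-1}]$ is
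uniquely $p$-divisible. By \ref{F2} we can take for $A'$ the $p$-completion of
$T$.
\end{proof}

\begin{proposition}[Fitting decomposition]\label{p:fitting}
Let $\mu$ be a partition of $X$ with axes $g$, $h$. Assume either that
$X\in\cP$ and $g$ is as in Lemma \ref{l:retract}, or that $X\in\cW_\Q$. Then
$X\cong A\times F$, where $\pi(A)$ and $\pi(F)$ correspond to the parts
$\pi^1$ and $\pi^0$ of $\pi(X)$ defined by $g$. If $X$ is indecomposable, then
$g$ or $h$ is an isomorphism.
\end{proposition}

\begin{proof}
We first check that $h$ is an automorphism of $\pi^0$. In case \ref{P3} this
holds because $h=1-g$ and the powers of $g$ tend to zero on $\pi^0$. In the
stable case $h(x)=g(x)^{-1}x$ commutes with $g$, so $h$ preserves $\pi^0$. If
$x\in\pi^0$ and $h(x)=1$, then $x=g(x)=g^N(x)=1$. The equation $x=g(x)h(x)$
shows, by induction on $N$, that $\ker g^N\subset h(\pi^0)$.

For $X\in\cP$ the decomposition now follows from Lemmas \ref{l:retract} and
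\ref{l:splitting}.

For $X\in\cW_\Q$ take the maps of spaces $\iota$ and $r$ from Lemma
\ref{l:retract}. Since $A'$ is the telescope of $g$, the image of $r^*$ is the
part $\pi^1$ of $\widetilde H^*(X;\Q)$. The map $\iota^*$ is injective on
$\pi^1$. It kills $\pi^0$, because $\iota$ factors through all powers of $g$.
Hence $\ker\iota^*=\pi^0$, and Lemma \ref{l:splitting} applies in $\cW_\Q$
with the roles of $\iota$ and $r$ interchanged.

Finally, $g$ is an isomorphism if $F$ is zero, and $h$ is an isomorphism if
$A$ is zero.
\end{proof}

Over $\Z$ or $\Zl$ an endomorphism need not be stable. We next show that for
an axis this failure comes from a very special part of $X_\Q$.

Let $X$ be simply connected and of finite type over a subring of $\Q$. Let
$\mu$ be a partition of $X$ for the product or for the wedge, with axes $g$,
$h$. Put $V=\pi_*(X)\otimes\Q$ in the first case and $V=\widetilde H_*(X;\Q)$
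in the second. Then $g+h=1$ on $V$, and we have a $g$-stable decomposition
\begin{equation}\label{eq:V}
V=V_0\oplus V_1\oplus V_2 .
\end{equation}
In each degree $g$ is nilpotent on $V_0$, $h$ is nilpotent on $V_1$, and both
are invertible on $V_2$.

\begin{lemma}\label{l:abelian-part}
In the product case $X_\Q\simeq K\times L$, where $K$ is a product of spaces
$K(\Q,n)$. In the wedge case $X_\Q\simeq K\vee L$, where $K$ is a wedge of
rational spheres. In both cases $K$ corresponds to $V_2$ and $L$ corresponds
to $V_0\oplus V_1$.
\end{lemma}

\begin{proof}
We work with $X_\Q$ in $\cP$ or in $\cW_\Q$. By Lemma \ref{l:closure} there is
a partition with first axis $gh$. Proposition \ref{p:fitting} for this
partition gives a decomposition $K\times L$ corresponding to
$V_2\oplus(V_0\oplus V_1)$; in the wedge case we dualize from cohomology to
homology. The composite
\[
K\times K\to X_\Q\times X_\Q\xrightarrow{\ \mu\ }X_\Q\to K
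\]
restricts to an isomorphism on each factor, since $g$ and $h$ are invertible
on $V_2$. Composing with the inverses of these restrictions makes $K$ an
H-space or a co-H-space, respectively. Now use \ref{F3}.
\end{proof}

\begin{proposition}\label{p:local-1}
An indecomposable space satisfying one of \ref{P1}, \ref{P2}, \ref{P3},
\ref{P5}, \ref{W1} is local.
\end{proposition}

\begin{proof}
By Proposition \ref{p:fitting} it remains to show that in case \ref{P5} an
axis $g$ is stable on each $\pi_n(X)$. Lemma \ref{l:abelian-part} gives
$V_2=0$. So $g^k(1-g)^k$ vanishes on $\pi_n(X)$ modulo torsion, for some $k$.
The polynomials $x^k$ and $(1-x)^k$ generate the unit ideal of $\Z[x]$. Hence
$\pi_n(X)$ modulo torsion is the sum of a part on which $g$ is nilpotent and a
part on which $g$ is invertible.

Thus the images of the powers of $g$ become stationary modulo torsion. So do
their intersections with the finite torsion subgroup, and therefore so do the
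images themselves. The kernels become stationary because $\pi_n(X)$ is
noetherian.
\end{proof}

\section{Realizing Idempotents}\label{s:idempotents}

The cases \ref{P4}, \ref{W2} and \ref{W3} remain. Here we construct self-maps
that induce idempotents.

Let $\mu$ be a partition of $X$ with axes $g$, $h$. Until Proposition
\ref{p:local-2} we assume that we are in one of two situations:
\begin{itemize}
\item the \emph{product case}: $X$ satisfies \ref{P4} and has only finitely
  many non-zero homotopy groups; we put $M=\pi_*(X)$;
\item the \emph{wedge case}: $X$ satisfies \ref{W2} or \ref{W3}; we put
  $M=\widetilde H_*(X;\Z)$.
\end{itemize}
So $M$ is finitely generated over $\Zl$ or $\Z$, and $V=M\otimes\Q$. Let $E$
be the ring of degree zero endomorphisms of $M$. We call an element of $E$
\textbf{realizable} if it is induced by a self-map of $X$. We have $g+h=1$ in
$E$. Put
\[
u_m=1-\bigl(1-g^{m!}\bigr)^{m!}\in E .
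\]
By Lemma \ref{l:closure} both $u_m$ and $1-u_m$ are realizable. For $m\gg0$
the element $u_m$ acts as $0$ on $V_0$ and as $1$ on $V_1$.

\begin{lemma}\label{l:telescopes}
Let $e\in E$ be an idempotent different from $0$ and $1$. Assume that $e$ and
$1-e$ are realizable and that $eg+(1-e)h$ is invertible. Then $X$ is
decomposable.
\end{lemma}

\begin{proof}
Let $r\colon X\to T$ and $r'\colon X\to T'$ be the maps to the telescopes of
self-maps realizing $e$ and $1-e$. By \ref{F1} they induce the projections
$M\to eM$ and $M\to(1-e)M$. In the product case $(r,r')\colon X\to T\times T'$
is therefore an equivalence. In the wedge case
$(r\vee r')\circ\mu\colon X\to T\vee T'$ induces $eg+(1-e)h$ on homology, so it
is an equivalence. Neither $T$ nor $T'$ is contractible.
\end{proof}

\begin{proposition}\label{p:W3}
A wedge indecomposable space satisfying \ref{W3} is local.
\end{proposition}

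\begin{proof}
By Lemma \ref{l:abelian-part} we have $V_2=0$. So $e=u_m$ is idempotent on $V$
for $m\gg0$, and $e^2-e$ is a torsion element of $E$. Choose $N>0$ such that
$NE$ is torsion free. In the finite ring $E/NE$ the element $g^{m!}$ is
idempotent for $m\gg0$, and then it equals $e$. Hence $e^2-e\in NE$, and so
$e^2=e$.

In $\Z[g]$ the element $e$ is a multiple of $g$, and $1-e$ is a multiple of
$h$. So $g$ is invertible on $eM$ and $h$ is invertible on $(1-e)M$. Lemma
\ref{l:telescopes} forces $e=1$ or $e=0$. Then $g$ or $h$ is a homology
isomorphism, hence an equivalence.
\end{proof}

In the $p$-local cases $V_2$ may be non-zero, and no polynomial in $g$ needs
to be a non-trivial idempotent. We correct $u_m$ by small maps that factor
through Eilenberg--MacLane spaces or spheres. We regard the space $\End(V_2)$
of degree zero endomorphisms of $V_2$ as a subspace of $E\otimes\Q$ by means
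of \eqref{eq:V}.

\begin{lemma}\label{l:correction}
Assume that $X$ is $p$-local. There is a $\Zl$-submodule $C\subset E$ such
that
\begin{enumerate}
\item the image of $C$ in $E\otimes\Q$ is a lattice of full rank in
  $\End(V_2)$;
\item if $u\in E$ is realizable and $c\in C$, then $u+c$ is realizable.
\end{enumerate}
\end{lemma}

\begin{proof}
The factors or summands of $K$ in Lemma \ref{l:abelian-part} give a
homogeneous basis of $V_2$. Extend the dual basis by zero on $V_0\oplus V_1$.
Fix a basis vector $v$ and a dual basis vector $\lambda$ of the same degree
$n$. It suffices to find $c\in E$ that is rationally a non-zero multiple of
$x\mapsto\lambda(x)v$ and such that $u+tc$ is realizable for all realizable
$u$ and all $t\in\Zl$. The module generated by these finitely many elements
$c$ then has the required properties.

\textbf{The product case.} Put $B=K(\Zl,n)$. The functional $\lambda$ is
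induced by a map $X_\Q\to K(\Q,n)$. So a non-zero multiple of $\lambda$ is
induced by a map $\xi\colon X\to B$.

The addition on the factor of $K$ belonging to $v$ gives a map
$\nu_0\colon X\times B\to X_\Q$. It restricts to the rationalization on $X$
and sends the generator of $\pi_n(B)$ to $v$. We claim that for $N\gg0$ the
map $\nu_0\circ(\id\times p^N)$ lifts to a map $\nu\colon X\times B\to X$ that
is the identity on $X$.

The fibre of $X\to X_\Q$ has only finitely many non-zero homotopy groups, and
they are abelian $p$-torsion groups. So there are finitely many successive
obstructions, each in a group $H^{j+1}(X\times B,X;D)$ with $D$ a $p$-torsion
group. As our spaces are of finite type, each obstruction class comes from a
finite subgroup of $D$. The algebra $H^*(B;\F_p)$ is generated by Steenrod
operations on the fundamental class. Hence $\id\times p$ acts as zero on
\[
H^*(X\times B,X;\F_p)=H^*(X;\F_p)\otimes\widetilde H^*(B;\F_p),
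\]
and it acts nilpotently if the coefficients form a finite $p$-group. So each
obstruction is removed by composing with a further power of $\id\times p$.
This proves the claim.

Let $c$ be induced by $\nu|_B\circ\xi$. If $f$ realizes $u$, then
$\nu\circ(f,t\xi)$ realizes $u+tc$.

\textbf{The wedge case.} Put $S=S^n_{(p)}$. A non-zero multiple of $v$ is
induced by a map $\xi\colon S\to X$. Pinching the summand of $K$ belonging to
$\lambda$ gives a map $X_\Q\to X_\Q\vee S_\Q$. Its first component is the
identity, and its second component induces $\lambda$.

By \ref{F5} the natural map between the fibres of $X\vee S_\Q\to X$ and
$X_\Q\vee S_\Q\to X_\Q$ is a homology isomorphism of simply connected spaces.
Thus $X\vee S_\Q$ is the homotopy pullback of $X_\Q\vee S_\Q$ along
$X\to X_\Q$. We obtain a map $X\to X\vee S_\Q$ whose first component is the
identity and whose second component induces $\lambda$.

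Now $X\vee S_\Q$ is the telescope of the self-map $\id\vee\,p$ of $X\vee S$,
and $X$ is the localization of a finite complex. So our map factors through a
finite stage, giving $\nu\colon X\to X\vee S$. The first component of $\nu$ is
the identity, and the second component $\nu_2$ induces a non-zero multiple of
$\lambda$. Let $c$ be induced by $\xi\nu_2$. If $f$ realizes $u$, then $\nu$
followed by $(f,t\xi)\colon X\vee S\to X$ realizes $u+tc$.
\end{proof}

\begin{proposition}\label{p:local-2}
An indecomposable space satisfying \ref{P4} or \ref{W2} is local.
\end{proposition}

\begin{proof}
Let $\mu$ be a partition of a space $X$ as in \ref{P4} or \ref{W2}, and assume
that neither axis is an equivalence. We show that $X$ is decomposable.

\textbf{The case that $M$ is finitely generated.} Put
$\widehat E=E\otimes\Z_p$ and $\varepsilon=\lim_m g^{m!}\in\widehat E$. This is
an idempotent, and it is also the limit of the $u_m$. On $M\otimes\Z_p$ the
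map $g$ is invertible on the image of $\varepsilon$, and $h$ is invertible on
its kernel. So $\varepsilon g+(1-\varepsilon)h$ is invertible, and our
assumption implies $\varepsilon\neq0,1$.

Choose $j\geq1$ such that $p^j\widehat E$ is torsion free. Let $\Lambda$ be
the image of $C$ in $\End(V_2)$. Its closure $\widehat\Lambda$ is open in
$\End(V_2)\otimes\Q_p$. Let $\varepsilon_2$ be the restriction of
$\varepsilon$ to $V_2\otimes\Q_p$. Fix $m$ so large that $u=u_m$ acts as $0$
on $V_0$ and as $1$ on $V_1$, and that
\[
u\in\varepsilon+p^j\widehat E,\qquad
u|_{V_2}\in\varepsilon_2+p^j\widehat\Lambda .
\]
In each degree $\varepsilon_2$ is conjugate to a diagonal idempotent, and
$GL_s(\Q)$ is dense in $GL_s(\Q_p)$. So there is an idempotent
$e_2\in\End(V_2)$ in $\varepsilon_2+p^j\widehat\Lambda$. Then
\[
e_2-u|_{V_2}\in p^j\widehat\Lambda\cap\End(V_2)=p^j\Lambda .
\]
Lift this difference to $c\in p^jC$ and put $e=u+c$.

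By Lemma \ref{l:correction} both $e$ and $1-e=(1-u)-c$ are realizable. The
element $e$ is idempotent on $V$ and congruent to $\varepsilon$ modulo
$p^j\widehat E$. So $e^2-e$ is a torsion element of $p^j\widehat E$, and hence
zero. The congruence also shows that $e\neq0,1$ and, by Nakayama's lemma, that
$eg+(1-e)h$ is invertible. Lemma \ref{l:telescopes} now decomposes $X$.

\textbf{The case \ref{P4} with bounded homology.} Let $H_i(X;\F_p)=0$ for
$i>d$. The partition $\mu$ induces a partition of each Postnikov section
$P_nX$. Choose $n\geq2d$ so large that neither of its axes is an equivalence.
By the first case $P_nX\simeq A\times F$ with $A$, $F$ not contractible.

The map $X\to P_nX$ is $(n+1)$-connected. So the mod $p$ homology of $P_nX$,
and hence that of $A$ and $F$, vanishes in degrees $d<i\leq n+1$. Take cell
structures on $A$ and $F$ as in \ref{F4}, and let $A'$ and $F'$ be the
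localized $d$-skeleta. The maps $A'\to A$ and $F'\to F$ are $(n+1)$-connected.
In particular $A'$ and $F'$ are not contractible.

The space $A'\times F'$ is the localization of a complex of dimension at most
$2d\leq n$. Hence $A'\times F'\to P_nX$ lifts to $X$. The lift is an
isomorphism on mod $p$ homology in degrees at most $n$, and both sides have no
mod $p$ homology in higher degrees. So it is an equivalence.
\end{proof}

\section{Indecomposables}\label{s:indec}

We can now prove the results announced in the introduction. In the categories
$\cW_R$ the word product still means wedge.

\begin{proposition}\label{p:existence}
A space $X$ satisfying one of \ref{P1}--\ref{P5} or \ref{W1}--\ref{W3} is a
product of indecomposable spaces, almost all of which are $n$-connected for
any given $n$.
\end{proposition}

\begin{proof}
We begin with $\cP$. Call a space \emph{$n$-indecomposable} if it is not a
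product of two spaces that both fail to be $n$-connected. In any finite
product decomposition of $X$, the number of factors that are not $n$-connected
is bounded in terms of $\pi_1(X),\dots,\pi_n(X)$. We can therefore choose, for
$n=0,1,2,\dots$, finite decompositions of $X$ into $n$-indecomposable factors,
each decomposition refining the preceding one.

Let $Y$ be a factor of level $n$ that is not $n$-connected. Exactly one of its
factors of level $n+1$ is not $n$-connected; call it the heir of $Y$. The
projection from $Y$ to its heir is bijective on $\pi_i$ for $i\leq n$.

Each factor of level $n$ that is not $n$-connected lies on a unique maximal
chain of successive heirs. Let $A_j$ be the telescope of the projections along
the chain $j$. If this chain starts at level $m$, then $A_j$ is
$(m-1)$-connected but not $m$-connected. The induced map $X\to\prod_jA_j$ is
bijective on $\pi_i$ for $i\leq n$, as one sees from the decomposition of
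level $n$. Since $n$ is arbitrary, it is an equivalence.

The same argument shows that $A_j$ is a factor of every member of the chain
$j$. So $A_j$ is $n$-indecomposable for all large $n$, and hence
indecomposable.

For wedges, the number of summands is bounded using homology. The inclusion of
the heir into $Y$ is $n$-connected and has a retraction. So it is bijective on
$\pi_i$ and on $H_i$ for $i\leq n$. Let $A_j$ be the homotopy limit of these
inclusions along the chain $j$. By \ref{F1} its map to the member of level $n$
is bijective on $\pi_i$, and hence on $H_i$, for $i\leq n$. Thus
$\bigvee_jA_j\to X$ is a homology isomorphism. The $A_j$ are indecomposable
for the same reason as before.
\end{proof}

\begin{theorem}\label{t:krs}
Let $X$ satisfy one of \ref{P1}--\ref{P5} or \ref{W1}--\ref{W3}. Then $X$ is a
product $\prod_jA_j$ of local objects in the category specified in Examples
\ref{ex:categories}. For every indecomposable $I$, the number $m_I(X)$ of
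indices $j$ with $A_j\cong I$ is finite. It is the same for all decompositions
of $X$ into indecomposables.
\end{theorem}

\begin{proof}
A decomposition exists by Proposition \ref{p:existence}. Every indecomposable
factor of $X$ is local, by Propositions \ref{p:local-1}, \ref{p:W3} and
\ref{p:local-2}.

Fix any decomposition $\prod_jA_j$ and an indecomposable factor $I$ of $X$.
Choose $n$ such that $I$ is not $n$-connected, and write
$X\cong A_1\times\dots\times A_s\times T$ with $T$ the product of the
$n$-connected $A_j$. None of the factors of $T$ is isomorphic to $I$.

Suppose that $X\cong I^m\times X'$ with $m\geq1$. By Proposition
\ref{p:exchange}, one of $A_1,\dots,A_s,T$ is isomorphic to $I\times F$. It
cannot be $T$, so it is some $A_j$, and then $F$ is zero. Moreover
$I^{m-1}\times X'$ is the product of $T$ and the remaining $A_k$. By
induction, at least $m$ of the $A_j$ are isomorphic to $I$. Hence the number
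of these $A_j$ is the largest $m$ such that $I^m$ is a factor of $X$, and this
depends only on $X$.
\end{proof}

\begin{corollary}\label{c:integral}
Let $Z$ be a simply connected finite complex.
\begin{enumerate}
\item If $Z_\Q$ has no factor $S^n_\Q$ with $n$ odd, then $Z$ can be cancelled
  from products of arbitrary connected spaces. This applies if $\chi(Z)\neq0$.
\item If $Z_\Q$ has no wedge summand $S^n_\Q$, then $Z$ can be cancelled from
  wedges of simply connected spaces of finite type over $\Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
For odd $n$ we have $K(\Q,n)=S^n_\Q$, and such a factor forces $\chi(Z)=0$.
For even $n$ a factor $K(\Q,n)$ is excluded because $Z$ has bounded homology.
So $Z$ satisfies \ref{P5} in (a), and it satisfies \ref{W3} in (b). The
decomposition of Theorem \ref{t:krs} is finite, again because the homology is
bounded. Now apply Corollary \ref{c:cancel}.
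\end{proof}

\begin{corollary}\label{c:genus}
Let $X$, $Y$, $Z$ be simply connected finite complexes and $m\geq1$. Each of
the relations
\[
X\times Z\simeq Y\times Z,\quad X\vee Z\simeq Y\vee Z,\quad X^m\simeq Y^m,\quad
\textstyle\bigvee^mX\simeq\bigvee^mY
\]
implies $X_{(p)}\simeq Y_{(p)}$ for all primes $p$. For simply connected
rational spaces of finite type, each of these relations implies $X\simeq Y$.
\end{corollary}

\begin{proof}
Localization preserves finite products and wedges of simply connected spaces.
In the cases \ref{P4}, \ref{W2}, \ref{P1} and \ref{W1} the multiplicities
$m_I$ are finite and additive, and they determine the homotopy type, by
Theorem \ref{t:krs}.
\end{proof}

\begin{examples}
Even-dimensional spheres, complex projective spaces and complex flag manifolds
can be cancelled from products, since their Euler characteristics are
positive.

Let $Z$ be a simply connected closed manifold that is not a rational homology
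sphere. A wedge summand $S^n_\Q$ of $Z_\Q$ would give a cohomology class that
is not a sum of products and that annihilates all classes of positive degree.
Poincar\'e duality rules this out. So $Z$ can be cancelled from wedges as in
Corollary \ref{c:integral}.\stopmark
\end{examples}

\begin{remark}
The boundedness conditions in \ref{P4} and \ref{W2} are used for the
correction of $u_m$ in Section \ref{s:idempotents}. We do not know whether
Theorem \ref{t:intro-krs} holds for all simply connected spaces of finite type
over $\Zl$. Wedges of spaces with non-trivial fundamental group are not
treated here.\stopmark
\end{remark}

\end{document}
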